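\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\DC}{\mathrm{DC}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Cantor spectrum on $\Z^d$]{Cantor spectrum for quasiperiodic Schr\"odinger operators on $\Z^d$ with monotone potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the operators $\ep\Delta+f(x+n\cdot\omega)$ on $\ell^2(\Z^d)$, in any dimension, with Diophantine $\omega$, Lipschitz monotone $f$, and $\ep>0$ in the regime of perturbative localization. For the sawtooth potential $f(x)=\{x\}$, we prove that the spectrum is a Cantor set for every such $\ep$. For an arbitrary real-valued Lipschitz monotone $f$, we prove the same for all but countably many $\ep$. If $f$ is a polynomial on $[0,1)$, then for almost every $\omega$ all gaps are open, again for all but countably many $\ep$. For $d\ge2$, Cantor spectrum in this class was previously known only for Baire generic $f$. The proofs rest on unique continuation arguments, on the lattice and in the parameter $\ep$.
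\end{abstract}
\maketitle

\section{Introduction and statements of the results}

\subsection{Motivation and the main results}
Let $d\ge1$, and let $f\colon\R\to\R$ have period $1$. We study the operators on $\ell^2(\Z^d)$ given by
\begin{equation}\label{eq_h}
(H_\ep(x)\psi)(n)=\ep(\Delta\psi)(n)+f(x+n\cdot\omega)\psi(n),\qquad (\Delta\psi)(n)=\sum_{|n'-n|=1}\psi(n').
\end{equation}
Here $|n|=|n_1|+\dots+|n_d|$, and $1,\omega_1,\dots,\omega_d$ are always rationally independent. The function $f$ is called {\it Lipschitz monotone} if
$$
f(y)-f(x)\ge y-x,\qquad 0\le x<y<1.
$$
Any other positive slope reduces to this one by rescaling. If, in addition, $f$ is bounded and continuous on $[0,1)$, it is called {\it sawtooth-type}. The model example is the sawtooth $f(x)=\{x\}$, the fractional part of $x$. For $\kappa,\tau>0$, we write $\omega\in\DC(\kappa,\tau)$ if
$$
\dist(n\cdot\omega,\Z)\ge\kappa|n|^{-\tau},\qquad n\in\Z^d\setminus\{0\}.
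$$
Let $\Sigma$ be the almost sure spectrum of \eqref{eq_h} and $N$ its integrated density of states. For sawtooth-type $f$, right continuity gives $\sigma(H_\ep(x))=\Sigma$ for all $x$. The {\it gap with label} $m\in\Z^d\setminus\{0\}$ is the interior of the set where $N$ equals $\{m\cdot\omega\}$. It is {\it open} if it is non-empty, and {\it closed} otherwise. By a Cantor set we mean a non-empty closed subset of $\R$ with no isolated points and no interior.

For $d=1$, Kachkovskiy, Parnovski, and Shterenberg \cite{KPS1} discovered that sawtooth-type potentials with Diophantine frequencies have Cantor spectrum. They deduced this from the localization results of \cite{JK1,JK2}. Jitomirskaya and Stoiber \cite{JS} have since reached all irrational frequencies for H\"older continuous $f$, which is the analogue of the Ten Martini theorem \cite{AJ}. Both proofs are one-dimensional, and the case $d\ge2$ was left as a question in \cite{KPS1}.

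Cantor spectrum is unusual in higher dimensions. The examples in \cite{DFG,HLQZ} are separable, and use one-dimensional spectra so thin that their sums contain no intervals. The operator \eqref{eq_h} does not separate, and its spectrum has positive measure. For small $\ep$, it is localized at every phase \cite{CSZ,KPS2}, and for sawtooth-type $f$ it has infinitely many gaps \cite{KPS2}. The closest earlier result is in \cite{KPS3}: for fixed Diophantine $\omega$ and small $\ep$, all gaps are open for a dense $G_\delta$ set of sawtooth-type functions. Those functions are produced by infinitely many perturbations. As far as we know, the question remained open for $d\ge2$ for every prescribed sawtooth-type $f$, including $\{x\}$.

In the next three theorems, $\omega\in\DC(\kappa,\tau)$, and $\ep_0=\ep_0(d,\kappa,\tau)>0$ is the localization threshold fixed in Proposition \ref{prop_loc}. It does not depend on $f$.

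\begin{thm}\label{th_saw}
Let $f(x)=\{x\}$. Then $\sigma(H_\ep(x))$ is a Cantor set for every $\ep\in(0,\ep_0]$ and every $x$.
\end{thm}

\begin{thm}\label{th_general}
Let $f\colon\R\to\R$ be any Lipschitz monotone function. Then $\Sigma$ is a Cantor set for all $\ep\in(0,\ep_0]$ outside an at most countable set.
\end{thm}

In Theorem \ref{th_general}, $f$ need not be continuous on $[0,1)$ or bounded from above. Finiteness of $f(0)$ cannot be dropped, since Maryland-type potentials have $\Sigma=\R$, see \cite{KPS1}. Our third result concerns the ``dry'' version of the problem.

\begin{thm}\label{th_dry}
Let $f$ be Lipschitz monotone and equal to a polynomial on $[0,1)$; for example, $f(x)=\{x\}$. Suppose that $\omega_1,\dots,\omega_d$ are algebraically independent over the field generated by its coefficients. Then each gap is open for all but finitely many $\ep\in(0,\ep_0]$. In particular, all gaps are open for all $\ep\in(0,\ep_0]$ outside an at most countable set.
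\end{thm}

Almost every $\omega$ satisfies these assumptions with some $\kappa,\tau$. Some restriction is needed in Theorem \ref{th_dry}: closed gaps were found in \cite{KPS3}, and Proposition \ref{prop_closed} shows that they occur under the assumptions of Theorem \ref{th_saw}. We do not know whether the exceptional set in Theorem \ref{th_general} is always empty.

\subsection{The spectral measure at the discontinuity}
Let $\{e_n\}$ be the standard basis, $P$ the projection onto $e_0$, and $\mu$ the spectral measure of $H_\ep(0)$ and $e_0$. At phase zero, the origin is the site that samples the jump of $f$. The argument of \cite{KPS1} uses the following theorem of Gordon \cite{G} and del Rio--Makarov--Simon \cite{DMS}.

\begin{prop}\label{prop_gordon}
If $e_0$ is a cyclic vector of a self-adjoint operator $A$, then the set of $t$ for which $A+tP$ has only isolated eigenvalues contains a dense $G_\delta$ subset of $\R$.
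\end{prop}

Combined with localization, it shows that $\supp\mu$ contains no intervals \cite{KPS1,KPS2}. The obstacle for $d\ge2$ is that $\supp\mu$ might be smaller than $\Sigma$: all eigenfunctions with energies in some interval might vanish at the origin. For the sawtooth, we exclude this without any smallness or Diophantine condition.

\begin{thm}\label{th_support}
Let $f(x)=\{x\}$, let $1,\omega_1,\dots,\omega_d$ be rationally independent, and let $\ep\neq0$ be arbitrary. Then $\supp\mu=\Sigma$. Consequently, if $H_\ep(0)+tP$ has pure point spectrum in an open interval $J$ for all $t$ in some non-degenerate interval, then $\Sigma\cap J$ contains no intervals.
\end{thm}

The proof has two steps. Between the jumps, changing $x$ only adds a constant to the operator. This allows us to show that a spectral projection which annihilates $e_0$ must, after shrinking the energy interval, annihilate $e_s$ for a relatively dense set of sites $s$. A dimension count then shows that the projection has zero density of states. The count extends the classical one behind the continuity of $N$, see \cite{CS,DS}.

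For nonlinear $f$ we use continuation in $\ep$ instead. It was shown in \cite{KPS3} that the eigenfunctions are $C^\infty$ in $\ep$, and that a gap whose label lies on a coordinate axis is open below a threshold depending on the label. If the eigenfunctions were analytic in $\ep$, Theorem \ref{th_general} would follow. However, the eigenvalues are not isolated, and such analyticity is not available. We prove two substitutes for it, Theorems \ref{th_interval} and \ref{th_single}. The first applies to all labels in an interval at once, and its proof is modelled on Holmgren's uniqueness theorem. The second applies to a single label. Its proof removes the small denominators by using translates of the eigenfunction itself, in the spirit of automatic reducibility in KAM theory.

\subsection{Structure of the paper}
Section 2 states the localization theorem of \cite{KPS2} and the consequences that we need. Theorems \ref{th_support} and \ref{th_saw} are proved in Section 3, Theorem \ref{th_general} in Section 4, and Theorem \ref{th_dry} in Section 5. The last three sections are independent of one another.

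\section{Eigenfunctions and spectral gaps}

We write $x_m:=\{m\cdot\omega\}$ and $b:=(1,0,\dots,0)\in\Z^d$. Inner products are linear in the second argument. The density of states measure is
$$
dN(J)=\int_0^1\|\one_J(H_\ep(x))e_n\|^2\,dx\qquad\text{for any }n\in\Z^d.
$$
It has no atoms, and its support is $\Sigma$, see \cite{CS,DS} and \cite[Chapter 9]{CFKS}.

\subsection{Localization}
The following is contained in \cite[Theorem 1.1 and Corollary 1.2]{KPS2}.

\begin{prop}\label{prop_loc}
There is $\ep_0=\ep_0(d,\kappa,\tau)\in(0,1)$ with the following property. Let $\omega\in\DC(\kappa,\tau)$, $|\ep|\le2\ep_0$, and let $f$ be Lipschitz monotone. Then there exist a $1$-periodic Lipschitz monotone function $E$ and a $1$-periodic family of real unit vectors $\psi(x)$ such that
\begin{equation}\label{eq_loc}
H_\ep(x)\psi(x)=E(x)\psi(x),\qquad \|\psi(x)-e_0\|\le\tfrac1{10},\qquad |\psi(x;n)|\le e^{-|n|}.
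\end{equation}
For every $x$, the vectors $\psi(x+m\cdot\omega;\,\cdot-m)$, $m\in\Z^d$, form an orthonormal basis of eigenvectors of $H_\ep(x)$, with the simple eigenvalues $E(x+m\cdot\omega)$.
\end{prop}

In \cite{KPS2}, the result is stated for $\ep>0$, with the stronger bounds $|\psi(x;0)-1|<\ep^{1/2}$ and $|\psi(x;n)|\le\ep^{|n|/2}$. Conjugation by $(-1)^{|n|}$ covers negative $\ep$, and simplicity allows one to choose real eigenvectors.

For the rest of this section we work under the assumptions of Proposition \ref{prop_loc}. Constants $C$ depend only on $d,\kappa,\tau$. We mostly use phase zero, and write
$$
H_\ep:=H_\ep(0),\quad V(n):=f(x_n),\quad E_m:=E(x_m),\quad \psi_m:=\psi(x_m;\,\cdot-m),\quad h_m:=\psi_m(0).
$$
The last three depend on $\ep$, and we have $\mu=\sum_m h_m^2\delta_{E_m}$. Monotonicity of $E$ gives
\begin{equation}\label{eq_sep}
|E_m-E_k|\ge|x_m-x_k|\ge\dist((m-k)\cdot\omega,\Z)\ge\kappa|m-k|^{-\tau},\qquad m\ne k.
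\end{equation}

For sawtooth-type $f$, the criterion in the next lemma is due to \cite{KPS3}. We include a proof, since we need one direction for general $f$.

\begin{lem}\label{lem_gap}
Let $m\neq0$. If $h_m\ne0$, then the gap with label $m$ is open. For sawtooth-type $f$, the converse holds and every bounded gap of $\Sigma$ has a label. If the set $\{x_m\colon h_m\ne0\}$ is dense in $(0,1)$, then $\Sigma$ is a Cantor set.
\end{lem}

\begin{proof}
By Proposition \ref{prop_loc}, $dN$ is the image of Lebesgue measure on $(0,1)$ under the strictly increasing function $E$. So $\Sigma$ has no isolated points, its bounded gaps are the non-empty intervals $(E(x-0),E(x+0))$ with $x\in(0,1)$, and $N=x$ on such an interval. If the jumps of $E$ are dense, then $\Sigma$ has no interior. Thus the last claim follows from the first.

Suppose that $E$ is continuous at $x_m$. Lower the value of $f$ at the integers by $1$. The new function is Lipschitz monotone; we mark the corresponding objects by tildes. For $x\notin\Z+\Z^d\cdot\omega$ the operator is unchanged, so $\tilde E(x)=E(x)$. By monotonicity, $\tilde E_m=E_m$. Since $\tilde H_\ep=H_\ep-P$,
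$$
0=(E_m-\tilde E_m)\la\tilde\psi_m,\psi_m\ra=\tilde\psi_m(0)\psi_m(0).
$$
If $\tilde\psi_m(0)=0$, then $H_\ep\tilde\psi_m=E_m\tilde\psi_m$, and $\tilde\psi_m=\psi_m$ by simplicity. In either case, $h_m=0$.

Now let $f$ be sawtooth-type. Suppose that $x\in(0,1)$ is not of the form $x_m$, or that $x=x_m$ and $h_m=\psi(x;-m)=0$. Dominated convergence gives $(H_\ep(y)-H_\ep(x))\psi(x)\to0$ as $y\to x$. Pairing with $\psi(y)$, we obtain $(E(y)-E(x))\la\psi(y),\psi(x)\ra\to0$. By \eqref{eq_loc} the inner product exceeds $1/2$, so $E$ is continuous at $x$.
\end{proof}

\subsection{Dependence on $\ep$}
Apart from \eqref{eq_glaeser}, the next two lemmas are elementary cases of the smooth perturbation theory of \cite{KPS3}. Primes denote derivatives in $\ep$.

\begin{lem}\label{lem_reg}
On $[-2\ep_0,2\ep_0]$, the functions $\psi_m$ and $E_m'=\la\psi_m,\Delta\psi_m\ra$ are Lipschitz in $\ep$ with constant $C$. Moreover,
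\begin{equation}\label{eq_glaeser}
|E_k'(\ep)-E_m'(\ep)|\le C|E_k(\ep)-E_m(\ep)|^{1/2},\qquad |\ep|\le\ep_0,\quad k,m\in\Z^d.
\end{equation}
\end{lem}

\begin{proof}
Mark the objects at $\ep+t$ by tildes. We have
\begin{equation}\label{eq_two}
(\tilde E_k-E_m)\la\tilde\psi_k,\psi_m\ra=t\la\tilde\psi_k,\Delta\psi_m\ra,
\end{equation}
and both inner products are $O(e^{-|k-m|/2})$ by \eqref{eq_loc}. Taking $k=m$ gives $|\tilde E_m-E_m|\le C|t|$. For $k\neq m$, we may therefore replace $E_m$ by $\tilde E_m$ in \eqref{eq_two}, with an error $O(|t|e^{-|k-m|/2})$. Then \eqref{eq_sep} yields
$$
|\la\tilde\psi_k,\psi_m\ra|\le C|t|\,|k-m|^\tau e^{-|k-m|/2}.
$$
So the component of $\psi_m$ orthogonal to $\tilde\psi_m$ has norm at most $C|t|$. These are unit vectors with positive inner product, and hence $\|\tilde\psi_m-\psi_m\|\le C|t|$. The formula for $E_m'$ now follows from \eqref{eq_two} with $k=m$.

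To prove \eqref{eq_glaeser}, we use the argument of Glaeser's inequality \cite{Gl}. Assume $x_k>x_m$. Then $g:=E_k-E_m$ is positive on all of $[-2\ep_0,2\ep_0]$. For $|\ep|\le\ep_0$ and $0<t\le\ep_0$,
$$
0\le g(\ep\pm t)\le g(\ep)\pm tg'(\ep)+Ct^2,\qquad\text{so}\qquad |g'(\ep)|\le g(\ep)/t+Ct.
$$
If $g(\ep)\le\ep_0^2$, take $t=g(\ep)^{1/2}$. Otherwise, use $|g'|\le4d$.
\end{proof}

For $m\ne0$, define
\begin{equation}\label{eq_cm}
c_m:=\sum\ \prod_{j=0}^{|m|-1}\frac1{V(m)-V(n^{(j)})},
\end{equation}
where the sum is over all nearest neighbor paths $0=n^{(0)},n^{(1)},\dots,n^{(|m|)}=m$.

\begin{lem}\label{lem_paths}
We have $h_m(\ep)=\ep^{|m|}(c_m+o(1))$ as $\ep\to0$. If $m$ is a non-zero multiple of $b$, then $c_m\ne0$.
\end{lem}

\begin{proof}
As $\ep\to0$, we have $E_m\to V(m)$ and $\psi_m\to e_m$. The values of $V$ are distinct, so for small $\ep$ and $|n|<|m|$,
$$
\psi_m(n)=\frac{\ep}{E_m-V(n)}\sum_{|n'-n|=1}\psi_m(n').
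$$
Iterate this $|m|$ times starting from $n=0$, divide by $\ep^{|m|}$, and let $\ep\to0$. Only the paths ending at $m$ survive. If $m$ is a multiple of $b$, there is exactly one such path.
\end{proof}

\section{The sawtooth potential}

In this section $\ep\ne0$ is fixed and is dropped from the notation. Localization is used only in the final deduction of Theorem \ref{th_saw}.

\subsection{Unique continuation from relatively dense sets}
An individual solution of a Schr\"odinger equation on $\Z^d$ can vanish on a very large set. The next lemma limits this for spectral subspaces. Let $\Lambda_L:=[-L,L]^d\cap\Z^d$.

\begin{lem}\label{lem_uc}
Let $H=\ep\Delta+V$, where $V$ is any bounded real potential. Let $S\subset\Z^d$ and an integer $R\ge1$ be such that every $n\in\Z^d$ has the form $s+kb$ with $s\in S$ and $0\le k\le R$. If a spectral projection $Q$ of $H$ satisfies $Qe_s=0$ for all $s\in S$, then
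$$
\sum_{n\in\Lambda_L}\|Qe_n\|^2\le|\Lambda_L\setminus\Lambda_{L-2R}|,\qquad L>2R.
$$
\end{lem}

\begin{proof}
Write $n=s+kb$. The vector $H^ke_s$ is supported in $\{n'\colon|n'-s|\le k\}$, and its value at $n$ is $\ep^k\neq0$. Every other point $n'$ of this ball satisfies $n'_1<n_1$ and $|n'-n|\le2R$. Since $QH^ke_s=H^kQe_s=0$, we obtain
$$
Qe_n\in\operatorname{span}\{Qe_{n'}\colon n'_1<n_1,\ |n'-n|\le2R\}.
$$
If $n\in\Lambda_{L-2R}$, all these $n'$ lie in $\Lambda_L$. By induction on $n_1$, every $Qe_n$ with $n\in\Lambda_L$ belongs to the span of the vectors $Qe_{n'}$ with $n'\in\Lambda_L\setminus\Lambda_{L-2R}$. This bounds the rank of the contraction $Q\one_{\Lambda_L}$, and hence the square of its Hilbert--Schmidt norm.
\end{proof}

\subsection{Dependence on the phase}
Let $f(x)=\{x\}$ and $K(x):=H(x)-x$. For $0\le x<y<1$,
\begin{equation}\label{eq_K}
K(x)-K(y)=\one_{M(x,y)},\qquad M(x,y):=\{n\colon x_{-n}\in(x,y]\}.
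\end{equation}
Thus $K$ changes only by jumps. At $x=x_{-n}$, $n\ne0$, its strong left limit is $K(x)+P_n$, where $P_n$ is the projection onto $e_n$. The jumps are dense, so the following statement needs a proof.

\begin{lem}\label{lem_jump}
Let $\phi\in C_c^\infty(\R)$ and $u(x):=\la e_0,\phi(K(x))e_0\ra$. Then, for $0<y<1$,
$$
u(y)-u(0)=\sum_{n\in M(0,y)}\big\la e_0,\big(\phi(K(x_{-n}))-\phi(K(x_{-n})+P_n)\big)e_0\big\ra.
$$
\end{lem}

\begin{proof}
The Dyson expansion in powers of $\ep\Delta$ gives, for $|s|\le|t|$ and all $x$,
$$
|\la e_n,e^{isK(x)}e_0\ra|\le w_t(n):=\min\Big\{1,\sum_{j\ge|n|}\frac{(2d|\ep t|)^j}{j!}\Big\}.
$$
For $|n|\ge4ed|\ep t|$ we have $w_t(n)\le2^{1-|n|}$. Hence $\sum_nw_t(n)=O((1+|t|)^d)$. By \eqref{eq_K} and Duhamel's formula,
$$
\|(e^{itK(x)}-e^{itK(y)})e_0\|\le|t|\sum_{n\in M(x,y)}w_t(n).
$$
Write $\phi(\lambda)=\int\hat\phi(t)e^{it\lambda}\,dt$, and let $w(n):=\int|t\hat\phi(t)|w_t(n)\,dt$. Then $\nu:=\sum_nw(n)\delta_{x_{-n}}$ is a finite measure, and $|u(y)-u(x)|\le\nu((x,y])$. It follows that $u$ is right continuous and of bounded variation, and that the measure $du$ is carried by the points $x_{-n}$. So $u(y)-u(0)$ is the sum of the jumps of $u$ in $(0,y]$, which is the claim.
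\end{proof}

\begin{proof}[Proof of Theorem \ref{th_support}]
Let $\mathcal C$ be the cyclic subspace of $H(0)$ generated by $e_0$, and let $A:=H(0)|_{\mathcal C}$. Then $\sigma(A)=\supp\mu\subset\Sigma$. Suppose that the inclusion is strict. The open set $\R\setminus\sigma(A)$ then has positive $dN$-measure, so it contains uncountably many points of $\Sigma$. It contains at most countably many points of $\sigma(A+P)$. We can therefore find $a\in\Sigma$ and $\delta\in(0,1)$ such that $J_0:=(a-2\delta,a+2\delta)$ meets neither $\sigma(A)$ nor $\sigma(A+P)$. The operators $H(0)$ and $H(0)+P$ coincide on $\mathcal C^\perp$. Hence, for every continuous $g$ supported in $J_0$,
\begin{equation}\label{eq_same}
g(H(0))=g(H(0)+P),\qquad g(H(0))e_0=0.
\end{equation}

Choose $\phi\in C_c^\infty(\R)$ which is positive on $(a-\delta,a+\delta)$ and zero elsewhere. If $x=x_{-n}\in(0,\delta)$, then the pair $H(x)$, $H(x)+P_n$ is a lattice translate of the pair $H(0)$, $H(0)+P$. Applying \eqref{eq_same} to $g=\phi(\cdot-x)$, we see that the corresponding term in Lemma \ref{lem_jump} vanishes. Therefore $u(x)=u(0)=0$ for all $x\in[0,\delta)$. With $J_1:=(a-\delta/2,a+\delta/2)$, this implies
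$$
\one_{J_1}(H(x))e_0=0,\qquad 0\le x<\delta/2.
$$
By covariance, for every $y$ the projection $\one_{J_1}(H(y))$ annihilates all $e_s$ with $\{y+s\cdot\omega\}<\delta/2$. Since $\omega_1$ is irrational, this set of sites satisfies the assumption of Lemma \ref{lem_uc}, with $R$ independent of $y$. Integrating the conclusion of that lemma in $y$, we obtain
$$
|\Lambda_L|\,dN(J_1)\le|\Lambda_L\setminus\Lambda_{L-2R}|.
$$
Letting $L\to\infty$ gives $dN(J_1)=0$, which contradicts $a\in\Sigma$. Thus $\supp\mu=\Sigma$.

The second claim now follows as in \cite{KPS1}. An open interval $J'\subset\Sigma\cap J$ would lie in $\sigma_{\rm ess}(A+tP)$ for all $t$. By Proposition \ref{prop_gordon}, for a dense set of $t$ it would contain no eigenvalues of $A+tP$. The operator $H(0)+tP$ would then have continuous spectrum in $J'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_saw}]
Let $0<x<y<1$. The interval $(E(x),E(y))$ meets $\Sigma$, so it has positive $\mu$-measure by Theorem \ref{th_support}. It therefore contains some $E_m$ with $h_m\ne0$, and then $x_m\in(x,y)$. It remains to apply Lemma \ref{lem_gap}.
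\end{proof}

\section{General monotone potentials}

Here $f$ is an arbitrary Lipschitz monotone function, and we use the assumptions and notation of Section 2. For a non-degenerate interval $I\subset(0,1)$, let
$$
Z(I):=\{\ep\in[-2\ep_0,2\ep_0]\colon h_m(\ep)=0\text{ for all $m$ with }x_m\in I\}.
$$

\begin{thm}\label{th_interval}
For every such $I$, the set $Z(I)\cap[0,\ep_0]$ is finite.
\end{thm}

Theorem \ref{th_general} follows at once. Indeed, if $\ep$ does not belong to $Z(I)$ for any $I$ with rational endpoints, then $\Sigma$ is a Cantor set by Lemma \ref{lem_gap}.

\subsection{The local step}
We will use the following standard form of the maximum principle.

\begin{lem}\label{lem_max}
Let $F$ be holomorphic near the disc $|z|\le r$, and suppose that $|F(z)|\le M|\im z|^{-p}$ for $|z|=r$, where $p$ is a positive integer. Then
$$
|F(z)|\le M\Big(\frac{2r}{r^2-|z|^2}\Big)^p,\qquad|z|<r.
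$$
\end{lem}

\begin{proof}
On the circle, $|z^2-r^2|=2r|\im z|$. Apply the maximum principle to $(z^2-r^2)^pF(z)$.
\end{proof}

The next lemma moves $\ep$ by a multiple of $\sqrt r$, at the cost of shortening $I$ by a multiple of $r$. The square root is essential: with steps of size $r$, the interval could be used up before $\ep$ reaches zero.

\begin{lem}\label{lem_step}
There is $c=c(d,\kappa,\tau)\in(0,\ep_0]$ with the following property. Let $\ep_*\in[0,\ep_0]$ be a limit point of $Z(I)$, and let $[x_m-3r,x_m+3r]\subset I$ with $r>0$. Then $h_m(\ep)=0$ whenever $|\ep-\ep_*|\le c\sqrt r$.
\end{lem}

\begin{proof}
Note that $r<1$. We measure energies from the tangent line to $E_m$ at $\ep_*$. Put
$$
D:=H_{\ep_*}-E_m(\ep_*),\qquad Y:=\Delta-E_m'(\ep_*),\qquad A(t):=D+tY.
$$
Then $\|Y\|\le4d$. For real $|t|\le\ep_0$, the operator $A(t)$ has eigenvectors $\psi_k(\ep_*+t)$. Its eigenvalues $\lambda_k(t)$ satisfy, by Lemma \ref{lem_reg} and \eqref{eq_sep},
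\begin{equation}\label{eq_lambda}
|\lambda_m(t)|\le Ct^2,\qquad|\lambda_k(t)-\lambda_m(t)|\ge3r\quad\text{if }x_k\notin I.
\end{equation}
For non-real $z$, the function
$$
F(t,z):=\la e_0,(A(t)-z)^{-1}e_0\ra
$$
is holomorphic in $t$ near the real axis. Let $\sum_{p\ge0}F_p(z)t^p$ be its Taylor series at $t=0$.

\smallskip
\noindent{\it Step 1: each $F_p$ extends holomorphically to $|z|<2r$.}
Choose distinct $t_j\to0$ with $\ep_*+t_j\in Z(I)$. By \eqref{eq_lambda}, for large $j$ the function $F(t_j,\cdot)$ is holomorphic near the disc $|z|\le2r$. The same is then true for the divided difference of $F$ in $t$ with nodes $t_j,\dots,t_{j+p}$. By the resolvent identity, for non-real $z$ this divided difference equals
$$
(-1)^p\la e_0,R_jYR_{j+1}Y\cdots YR_{j+p}e_0\ra,\qquad R_i:=(A(t_i)-z)^{-1}.
$$
It is bounded by $(4d)^p|\im z|^{-p-1}$ and converges to $F_p(z)$ as $j\to\infty$. By Lemma \ref{lem_max}, the divided differences are locally bounded in $|z|<2r$, uniformly in $j$. Montel's theorem gives the extension.

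\smallskip
\noindent{\it Step 2: a resolvent bound for complex $t$.}
We claim that, for a small $c_1=c_1(d,\kappa,\tau)>0$,
\begin{equation}\label{eq_res}
\|(A(t)-z)^{-1}\|\le\frac C{|\im z|}\qquad\text{if}\quad|z|=r,\ \ z\notin\R,\ \ t\in\C,\ \ |t|\le\frac{c_1|\im z|}{\sqrt r}.
\end{equation}
We work in the basis $\{\psi_k(\ep_*)\}$. There $D$ is diagonal, with entries $D_k=E_k-E_m$. Let $W$ be the diagonal part of $Y$. Its entries are $W_k=E_k'-E_m'$, so $|W_k|\le C|D_k|^{1/2}$ by \eqref{eq_glaeser}. Define
$$
B_{kk}:=0,\qquad B_{kl}:=\frac{\la\psi_k,\Delta\psi_l\ra}{E_k-E_l}\quad(k\ne l).
$$
By \eqref{eq_loc} and \eqref{eq_sep}, $|B_{kl}|\le C|k-l|^\tau e^{-|k-l|/2}$, so $\|B\|\le C$. We have $DB-BD=Y-W$. In particular, $B$ is also bounded by $C$ on the domain of $D$ with the graph norm. A direct computation gives
\begin{equation}\label{eq_conj}
(1+tB)(A(t)-z)=(D+tW-z)(1+tB)+t^2(BY-WB).
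\end{equation}
Let $t,z$ be as in \eqref{eq_res}. Then $|t|\le c_1$ and $|t|^2\le c_1^2|\im z|$. Also, $(|D_k|/r)^{1/2}\le1+|D_k-z|/r$, and therefore
$$
|tW_k|\le Cc_1|\im z|\Big(1+\frac{|D_k-z|}r\Big)\le2Cc_1|D_k-z|.
$$
For small $c_1$ we obtain $\|(D+tW-z)^{-1}\|\le2/|\im z|$. The operator $1+tB$ is close to the identity, both on $\ell^2(\Z^d)$ and on the domain of $D$, and the last term of \eqref{eq_conj} has norm at most $Cc_1^2|\im z|$. A Neumann series now gives \eqref{eq_res}.

\smallskip
\noindent{\it Step 3: summation of the series.}
By \eqref{eq_res} and Cauchy's estimates in $t$,
$$
|F_p(z)|\le C(\sqrt r/c_1)^p\,|\im z|^{-p-1},\qquad|z|=r.
$$
Step 1 allows us to apply Lemma \ref{lem_max}, which yields
$$
|F_p(z)|\le\frac{3C}r\Big(\frac3{c_1\sqrt r}\Big)^p,\qquad|z|\le r/2.
$$
So $\sum_pF_p(z)t^p$ is holomorphic for $|t|<c_1\sqrt r/3$, $|z|<r/2$. For real $t$ and non-real $z$ it equals $F(t,z)$, by analyticity in $t$. Hence, for these real $t$, the function $F(t,\cdot)$ extends holomorphically to $|z|<r/2$, and the spectral measure of $A(t)$ and $e_0$ has no atoms in $(-r/2,r/2)$. If $|t|\le c\sqrt r$ with $c$ small, then $\lambda_m(t)$ lies in this interval by \eqref{eq_lambda}. The mass at $\lambda_m(t)$ is $h_m(\ep_*+t)^2$, which must therefore vanish.
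\end{proof}

\subsection{Proof of Theorem \ref{th_interval}}
Suppose that $Z(I)$ has a limit point $\ep_*\in[0,\ep_0]$. Fix a small $r>0$. Let $I_j$ be obtained from $I$ by removing a closed piece of length $3rj$ at each end, with $I_0:=I$, and let
$$
\ep^{(j)}:=\max\{\ep_*-jc\sqrt r,\,0\}.
$$
If $\ep^{(j)}$ is a limit point of $Z(I_j)$, then Lemma \ref{lem_step} shows that $Z(I_{j+1})$ contains the whole interval $[\ep^{(j)}-c\sqrt r,\ep^{(j)}+c\sqrt r]$. In particular, $\ep^{(j+1)}$ is a limit point of $Z(I_{j+1})$.

Take $j=\lceil\ep_0/(c\sqrt r)\rceil$. Then $\ep^{(j)}=0$ and $3rj=O(\sqrt r)$, so $I_j$ is non-degenerate if $r$ is small enough. Since $\omega_1$ is irrational, $I_j$ contains a point $x_m$ with $m$ a non-zero multiple of $b$. The zeros of $h_m$ then accumulate at $\ep=0$, which contradicts Lemma \ref{lem_paths}. \qed

\section{Opening of individual gaps}

\subsection{A dichotomy for each gap}
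We keep the assumptions and notation of Section 2. In this subsection $f$ is also Lipschitz continuous on $[0,1)$, and constants may depend on $f$ and on the label $m$.

\begin{thm}\label{th_single}
Let $f$ be Lipschitz monotone and Lipschitz continuous on $[0,1)$, and let $m\ne0$. Then either $h_m$ vanishes identically on $(-2\ep_0,2\ep_0)$, or its zeros there are isolated. In particular, if $c_m\ne0$, the gap with label $m$ is open for all but finitely many $\ep\in(0,\ep_0]$.
\end{thm}

The implicit function theorem does not apply to the eigenvalue equation, because the differences $E_{m+s}-E_m$ can be arbitrarily small. For each resonant $s$, we add one more equation, obtained from Green's identity for the eigenfunction and its translate by $s$. The linearization of the enlarged system turns out to be bounded from below.

\begin{proof}
Let $\ep_*\in(-2\ep_0,2\ep_0)$ be a limit point of zeros of $h_m$. We will show that $h_m$ vanishes near $\ep_*$. The set of such limit points is then both open and closed, which gives the dichotomy. The last claim follows from Lemmas \ref{lem_paths} and \ref{lem_gap}.

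\smallskip
\noindent{\it Step 1: the additional equations.}
For $s\ne0$, let $\theta_s\in(-1/2,1/2)$ be congruent to $s\cdot\omega$ modulo $1$, and put
$$
\rho_s:=(\kappa/|\theta_s|)^{1/\tau}\le|s|,\qquad U_s:=\{n\colon|n|\le\rho_s/2\}.
$$
If $n\in U_s\setminus\{0\}$, then $\dist(n\cdot\omega,\Z)>|\theta_s|$, so $x_{n+s}=x_n+\theta_s$. Therefore the numbers
$$
a_s(n):=\frac{V(n+s)-V(n)}{\theta_s}\quad(n\in U_s\setminus\{0\}),\qquad a_s(0):=0,
$$
are bounded by the Lipschitz constant of $f$. Define bilinear forms
$$
\Gamma_s^\ep(u,v):=\sum_{n\in U_s}a_s(n)u(n)v(n+s)+\frac\ep{\theta_s}\sum_{\substack{n\in U_s,\ n'\notin U_s\\|n-n'|=1}}\big(u(n)v(n'+s)-u(n')v(n+s)\big).
$$
Suppose that $H_\ep u=\lambda u$, $H_\ep v=\tilde\lambda v$, and $u(0)=0$. Sum the expression $u(n)(H_\ep v)(n+s)-v(n+s)(H_\ep u)(n)$ over $n\in U_s$. The edges inside $U_s$ cancel, and we obtain
\begin{equation}\label{eq_green}
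\Gamma_s^\ep(u,v)=\frac{\tilde\lambda-\lambda}{\theta_s}\sum_{n\in U_s}u(n)v(n+s).
\end{equation}
The condition $u(0)=0$ removes the only term that could involve the jump of $f$.

Let $\rho\ge8+2|m|$ be a large number, to be fixed in Step 2, and let $S:=\{s\ne0\colon\rho_s\ge\rho\}$. The constants $C$ below do not depend on $\rho$. Let $X$ be the real Hilbert space of sequences on $\Z^d$ with the norm
$$
\|u\|_X^2:=\sum_n(1+|n|)^{2(\tau+d)}u(n)^2.
$$
Any matrix with exponential off-diagonal decay is bounded on $X$. Denote by $\Gamma^\ep(u,v)$ the sequence $(\Gamma_s^\ep(u,v))_{s\in S}$, extended by zero outside $S$.

At both ends $n$ of a boundary edge of $U_s$, we have $|\theta_s|^{-1}\le C(1+|n|)^\tau$. Hence
\begin{equation}\label{eq_point}
|\Gamma_s^\ep(u,v)|\le C\sum_{|n|\le|s|/2+1}(1+|n|)^\tau\Big(\max_{|n'-n|\le1}|u(n')|\Big)|v(n+s)|.
\end{equation}
For $s\in S$, every term has $|n+s|\ge|s|/4\ge\rho/4$. By the Cauchy--Schwarz inequality, the sum over all $n$ of the factors multiplying $|v(n+s)|$ is at most $C\|u\|_X$. Minkowski's inequality gives
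\begin{equation}\label{eq_bilinear}
\|\Gamma^\ep(u,v)\|_X\le C\|u\|_X\,\|\one_{\{|n|\ge\rho/4\}}v\|_X.
\end{equation}
Consequently,
$$
\Phi(\ep,u,\lambda):=\big((H_\ep-\lambda)u,\ \la u,u\ra-1,\ \Gamma^\ep(u,u)\big)
$$
is a continuous polynomial map from $\R\times X\times\R$ to $X\oplus\R\oplus X$; the inner product here is that of $\ell^2$. By \eqref{eq_green},
\begin{equation}\label{eq_solves}
\Phi(\ep,\psi_m(\ep),E_m(\ep))=0\qquad\text{whenever}\quad h_m(\ep)=0.
\end{equation}

\smallskip
\noindent{\it Step 2: the linearization is bounded from below.}
In this step, everything is evaluated at $\ep_*$, and $\psi:=\psi_m$. Note that $\psi(0)=0$. The derivative of $\Phi$ in $(u,\lambda)$ at $(\psi,E_m)$ is
$$
T(v,\eta)=\big((H_{\ep_*}-E_m)v-\eta\psi,\ 2\la\psi,v\ra,\ \Gamma(\psi,v)+\Gamma(v,\psi)\big).
$$
Expand $v=\sum_k\xi_k\psi_{m+k}$. By \eqref{eq_loc}, the norms $\|v\|_X$ and $\|\xi\|_X$ are equivalent. In the same basis, the first component of $T(v,\eta)$ has coefficients $-\eta$ for $k=0$ and $(E_{m+k}-E_m)\xi_k$ for $k\ne0$. The second component is $2\xi_0$. For $k\notin S\cup\{0\}$, \eqref{eq_sep} gives $|E_{m+k}-E_m|\ge|\theta_k|>\kappa\rho^{-\tau}$. Therefore,
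\begin{equation}\label{eq_nonres}
|\eta|+\|\one_{\Z^d\setminus S}\,\xi\|_X\le C\rho^\tau\|T(v,\eta)\|.
\end{equation}

The third component controls the remaining coefficients. For $s\in S$,
$$
\Gamma_s(\psi,v)=\sum_kM_{sk}\xi_k,\qquad M_{sk}:=\Gamma_s(\psi,\psi_{m+k}).
$$
By \eqref{eq_point} and \eqref{eq_loc}, $|M_{sk}|\le Ce^{-|s-k|/2}$. By \eqref{eq_green} and \eqref{eq_sep},
$$
|M_{ss}|=\frac{|E_{m+s}-E_m|}{|\theta_s|}\,\big|\la\one_{U_s}\psi,\psi_{m+s}(\cdot+s)\ra\big|\ge\frac12,
$$
because $m\in U_s$ and both vectors in the inner product are within $1/10$ of $e_m$. Distinct $s,k\in S$ satisfy $\dist((s-k)\cdot\omega,\Z)\le2\kappa\rho^{-\tau}$, so $|s-k|\ge2^{-1/\tau}\rho$. Thus the off-diagonal part of $(M_{sk})_{s,k\in S}$ has norm $o(1)$ on $X$ as $\rho\to\infty$. Also, $\|\Gamma(v,\psi)\|_X\le o(1)\|v\|_X$ by \eqref{eq_bilinear}. Together, these estimates give
$$
\tfrac12\|\one_S\,\xi\|_X\le\|T(v,\eta)\|+C\|\one_{\Z^d\setminus S}\,\xi\|_X+o(1)\|\xi\|_X.
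$$
Fix $\rho$ so large that the factor $o(1)$ is below $1/4$. In view of \eqref{eq_nonres}, $T$ is then bounded from below.

\smallskip
\noindent{\it Step 3: conclusion.}
By Step 2, $T^*T$ is invertible. Apply the analytic implicit function theorem to the equation $T^*\Phi=0$. Its solutions near $(\ep_*,\psi,E_m(\ep_*))$ form a real analytic curve $(\ep,u(\ep),\lambda(\ep))$.

By Lemma \ref{lem_reg} and \eqref{eq_loc}, the map $\ep\mapsto\psi_m(\ep)$ is continuous in $X$. Hence \eqref{eq_solves} shows that $(u(\ep),\lambda(\ep))=(\psi_m(\ep),E_m(\ep))$ at all zeros of $h_m$ close to $\ep_*$. The analytic functions $\Phi(\ep,u(\ep),\lambda(\ep))$ and $\la e_0,u(\ep)\ra$ vanish at these points, which accumulate at $\ep_*$. So both vanish identically near $\ep_*$.

Thus $u(\ep)$ is an eigenvector of $H_\ep$ that vanishes at the origin. For $\ep$ near $\ep_*$ it is not orthogonal to $\psi_m(\ep)$. Since the eigenvalues are simple, the two vectors are proportional, and $h_m(\ep)=0$.
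\end{proof}

\subsection{Proof of Theorem \ref{th_dry}}
By Theorem \ref{th_single}, it suffices to show that $c_m\ne0$ for all $m\ne0$. Let $f=p$ on $[0,1)$, where $p$ has degree $q\ge1$ and leading coefficient $a$. Let $\mathbb F$ be the field generated by the coefficients of $p$. Freeze the integers $l_n:=\lfloor n\cdot\omega\rfloor$, and replace each $V(n)$ in \eqref{eq_cm} by $p(n\cdot y-l_n)$, where $y=(y_1,\dots,y_d)$ is a variable. This produces a rational function $\mathcal R\in\mathbb F(y_1,\dots,y_d)$. Its denominators do not vanish at $\omega$, and $\mathcal R(\omega)=c_m$.

Set $y_i=t\operatorname{sgn}m_i$. Along every path in \eqref{eq_cm}, we then have $n^{(j)}\cdot y=jt$. As $t\to+\infty$, the contribution of each path is asymptotic to the same non-zero quantity
$$
\prod_{j=0}^{|m|-1}\frac1{a(|m|^q-j^q)t^q}.
$$
So $\mathcal R$ is not identically zero. By algebraic independence, $\mathcal R(\omega)\ne0$. \qed

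\subsection{A closed gap for the sawtooth}
The first examples of closed gaps for sawtooth-type potentials were given in \cite{KPS3}. We record one for $f(x)=\{x\}$. It shows that the conclusion of Theorem \ref{th_saw} cannot be strengthened to all gaps being open.

\begin{prop}\label{prop_closed}
Let $d=2$ and $f(x)=\{x\}$. There are $\kappa,\tau$ such that, for every $\ep_1\in(0,\ep_0]$, the gap with label $m=(3,1)$ is closed for some $\omega\in\DC(\kappa,\tau)$ and some $\ep\in(0,\ep_1]$.
\end{prop}

\begin{proof}
Let $\omega=(\alpha,1+a-2\alpha)$, where $0<a<\alpha<1/3$. At $n=(0,0),\dots,(3,0)$, the differences $V(m)-V(n)$ are $a+\alpha$, $a$, $a-\alpha$, $a-2\alpha$. At $n=(0,1),(1,1),(2,1)$, they are $3\alpha-1$, $2\alpha-1$, $\alpha$. Summing over the four paths, we find
$$
c_m=\frac{\alpha(3-a)-(a^2-a+1)}{a\alpha(a+\alpha)(2\alpha-a)(1-2\alpha)(1-3\alpha)}.
$$
So $c_m$ changes sign across the curve $\alpha=(a^2-a+1)/(3-a)$, which passes through $a=1/5$, $\alpha=3/10$. Choose $\omega_*$ on this curve with $a$ a cubic irrational close to $1/5$. Then $1,a,\alpha$ are algebraic and rationally independent. By Liouville's inequality, $\omega_*\in\DC(2\kappa,\tau_*)$ for some $\kappa,\tau_*$.

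Fix $\tau>2\tau_*+4$. In the $r$-neighborhood of $\omega_*$, the conditions defining $\DC(\kappa,\tau)$ hold automatically for $|n|\le L:=(\kappa/r)^{1/(\tau_*+1)}$. The remaining conditions exclude a set of measure $O(L^{2-\tau})=o(r^2)$. Hence $\DC(\kappa,\tau)$ accumulates at $\omega_*$ from both sides of the curve.

For fixed $\ep$, the value $h_m$ is continuous in $\omega\in\DC(\kappa,\tau)$. Indeed, along a convergent sequence of frequencies, the potentials converge pointwise and the vectors $\psi_m$ are precompact in $\ell^2$ by \eqref{eq_loc}. Each limit point is a real unit eigenvector within $1/10$ of $e_m$, so it is the vector $\psi_m$ of the limiting operator.

If $h_m(\ep_1)=0$ at $\omega_*$, we are done by Lemma \ref{lem_gap}. Otherwise, choose $\omega\in\DC(\kappa,\tau)$ near $\omega_*$ for which $c_m$ and $h_m(\ep_1)$ have opposite signs. By Lemma \ref{lem_paths} and continuity, $h_m$ has a zero in $(0,\ep_1)$. There the gap is closed, again by Lemma \ref{lem_gap}.
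\end{proof}

\end{document}
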